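\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumitem,hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem*{rem}{Remark}

\def\CC{\mathbb{C}}
\def\QQ{\mathbb{Q}}
\def\cF{\mathcal{F}}
\def\cE{\mathcal{E}}
\def\cR{\mathcal{R}}
\def\cX{\mathcal{X}}
\def\cZ{\mathcal{Z}}
\def\fA{\mathfrak{A}}
\def\fB{\mathfrak{B}}
\def\fa{\mathfrak{a}}
\def\fg{\mathfrak{g}}
\def\hol{{\sf Holant}}
\def\numP{{\sf \#P}}
\def\FP{{\sf FP}}
\def\St{\Sigma_2^{\rm p}}
\def\hc#1{\langle #1\rangle_{\rm h}}
\def\kb#1{|#1\rangle\langle #1|}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}
\setlist[description]{font=\normalfont\itshape}

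\title{Closed holant clones and a dichotomy for holant problems\\ over all finite domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify holant problems over every finite domain, for arbitrary finite sets of algebraic complex-valued functions. No symmetry is assumed and no auxiliary functions are supplied. Each such problem is either \numP-hard or solvable exactly in polynomial time with an oracle for $\St$. The proof attaches a Zariski-closed holant clone to each instance, after holographic transformations have been used to minimise its norm. This clone is always closed under complex conjugation. The problem is \numP-hard if one of these clones contains a positive semidefinite unital quantum channel that is not a projection. Otherwise, every instance degenerates to a network built from classical labels, closed loops and stabiliser states. Unless the polynomial hierarchy collapses, this determines exactly which holant problems are \numP-hard.
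\end{abstract}

\section{Introduction}

Many partition functions are obtained by colouring the edges of a graph, scoring the colours that meet at each vertex, and summing the product of the scores over all colourings. Three examples show the range of this construction.
\begin{description}
\item[Perfect matchings:] There are two colours. A vertex scores $1$ if it sees the second colour exactly once, and $0$ otherwise.
\item[Edge colourings:] There are $q$ colours. A vertex scores $1$ if the colours that it sees are distinct, and $0$ otherwise.
\item[Quantum circuits:] The edges are the wires of a circuit, the colours are basis states, and a gate scores one of its matrix entries. The sum is an amplitude.
\end{description}
The holant framework covers all three. Fix a domain $[q]=\{1,\ldots,q\}$ and a finite set $\cF$ of functions from powers of $[q]$ to the algebraic complex numbers. A \emph{signature grid} $\Omega$ over $\cF$ is a multigraph with edge set $E$ in which each vertex $v$ carries a function $f_v\in\cF$, whose arguments are matched with the edge ends at $v$.
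\begin{description}[noitemsep]
\item[Name] $\hol(\cF)$
\item[Instance] A signature grid $\Omega$ over $\cF$.
\item[Output] $Z_\Omega=\sum_{y\colon E\to[q]}\prod_v f_v(y|_v)$, where $y|_v$ lists the colours at $v$.
\end{description}
The central question of the area asks for which sets $\cF$ this problem is \numP-hard.

If $\cF$ contains the equality functions of all arities up to three, we have a weighted counting Constraint Satisfaction Problem (CSP). Here the answer is known on every finite domain. Following work of Bulatov and Grohe~\cite{BG05}, Bulatov~\cite{Bul} and Dyer and Richerby~\cite{DR}, Cai and Chen~\cite{CC} proved a dichotomy between polynomial time and \numP-hardness. Liu and Meng~\cite{LM} showed that its criterion is decidable. These arguments rely throughout on being able to copy a variable.

Without equality functions, the answer is known for $q=2$. The conservative case, in which unary functions are free, was settled by Cai, Lu and Xia~\cite{CLX}. Later steps covered symmetric functions~\cite{CGW}, real-valued functions~\cite{SC} and conjugation-closed sets~\cite{GST}. Liu, Meng and Wang~\cite{LMW} have now completed the Boolean classification. One ingredient, the classification of weighted Eulerian orientations, was first obtained with an {\sf NP} oracle on the easy side~\cite{MWX}. The oracle was later replaced by linear programming~\cite{GSS}.

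For $q\ge3$, the known classifications are much narrower. Cai and Ihm~\cite{CI} treat symmetric functions on three colours in the conservative case. Li~\cite{Li} treats one real symmetric ternary function on four colours, also in the conservative case. Cai, Guo and Williams~\cite{CGW2} treat one symmetric ternary function that is invariant under permutations of the colours.

Backens and Goldberg~\cite{BaGo} introduced \emph{holant clones} to describe what gadgets can express. They showed that a conservative Boolean problem is hard, even to approximate, precisely when its clone contains every function (assuming $\FP\ne\numP$). We use clones to classify exact computation in full generality. To do so, we close them in the Zariski topology, and we attach them to instances rather than to the set $\cF$.

{\bf First contribution:\quad} Positivity arguments need the complex conjugates of the given functions, but adding these to $\cF$ can turn an easy problem into a hard one. This happens, for example, for the tractable class $K_1\circ\mathcal M$ of~\cite{BaGo}. We show that conjugates come for free once an instance is put into \emph{minimal form}, by minimising its norm over holographic transformations on the individual edges: the closed clone generated by a minimal form is closed under conjugation (Proposition~\ref{prop:selfadjoint}). Minimal forms of tensor networks were studied by Acuaviva et al.~\cite{Acu}. Invariant theory was applied to gadgets by Schrijver~\cite{Sch}, and to orbit closures of signature sets by Cai and Young~\cite{CY}. Our additional observation is that a minimal form remains minimal under tensor powers. This takes us from linear spans of gadgets to their Zariski closures.

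{\bf Second contribution:\quad} We give a single criterion for hardness. A clone is \emph{noiseless} if every unital, completely positive, positive semidefinite map in it is a projection. This is a non-commutative version of the rank-one condition of~\cite{BG05}.

\begin{thm}[Informal statement of Proposition~\ref{prop:hard}]
If the clone of some minimal form is not noiseless, then $\hol(\cF)$ is \numP-hard.
\end{thm}

{\bf Third contribution:\quad} We determine the structure of minimal forms whose clones are noiseless. Each edge carries a classical label. Once the labels are fixed, the network splits into closed loops and a network of stabiliser states. This leads to our main result.

\begin{thm}[Informal statement of Theorem~\ref{thm:main}]
For every $q$ and every $\cF$, either $\hol(\cF)$ is \numP-hard, or the statement ``$Z_\Omega=z$'' can be decided in $\St$, and hence $\hol(\cF)\in\FP^{\St}$.
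\end{thm}

By Toda's theorem~\cite{Toda}, the two cases are exclusive unless the polynomial hierarchy collapses. The result also holds for bipartite holant problems (Corollary~\ref{cor:covers}). It falls short of a dichotomy between $\FP$ and \numP-hardness: we do not know how to find the minimal form and its structure in polynomial time. We also do not prove that the criterion is decidable.

Several tools come from elsewhere. We use the recovery map of Petz~\cite{Petz}, and the commutation property in Lemma~\ref{lem:petz} is that of the ``sums of triangle states'' of Zou et al.~\cite{Zou}. The second-order construction in Lemma~\ref{lem:local} is in the style of Hamiltonian gadgets~\cite{PM}. The summation in Lemma~\ref{lem:marginals} follows Cai and Chen~\cite{CC}, with the Mal'tsev arguments of~\cite{BD,DR,LM}.

\section{Preliminaries}

All Hilbert spaces are finite-dimensional. For a vector $\psi$, we write $\psi^\dagger$ for the dual vector and $\kb\psi$ for $\psi\otimes\psi^\dagger$. The \emph{marginals} of $\psi$ are the partial traces of $\kb\psi$. The space $\End(B)$ has inner product $\tr(a^\dagger b)$. Real powers of a positive semidefinite operator $T$ are taken on its support, so $T^0$ is the projection onto the support. The symbol $\le$ denotes polynomial-time Turing reducibility. Outputs are represented in a fixed number field.

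\subsection{Minimal forms}

Let $\Omega$ be a connected signature grid with at least one edge, and orient its edges arbitrarily. We put the space $\CC^q$ at the tail of each edge and its dual at the head. Each $f_v$ is then a tensor, and $Z_\Omega$ is the full contraction of these tensors. The group $\prod_{e\in E}\GL_q(\CC)$ acts on the tuple $f=(f_v)$ by holographic transformations, and this action preserves $Z_\Omega$.

A \emph{minimal form} of $\Omega$ is a tuple $\hat f=(\hat f_v)$ with algebraic entries that minimises $\sum_v\|\hat f_v\|^2$ over the closure of the orbit of $f$. The minimisers form a non-empty semi-algebraic set defined over the real algebraic numbers, so a minimal form exists.

A tuple is \emph{balanced} if, for every edge, the marginal at its tail is the transpose of the marginal at its head. Differentiating the norm shows that $\hat f$ is balanced. Taking traces shows that all $\hat f_v$ have the same norm. Let $V_e\subseteq\CC^q$ be the support of the marginal at the tail of $e$. We regard $\hat f_v$ as a tensor in the spaces $V_e$ and $V_e^*$ at $v$.

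\subsection{Known results that we will use}

\begin{thm}[Bulatov and Grohe~\cite{BG05}]\label{thm:BG}
Let $M$ be a symmetric matrix of rank at least $2$ with positive algebraic entries. Given a graph, it is \numP-hard to compute $\sum_\sigma\prod_{uv}M_{\sigma(u)\sigma(v)}$, where $\sigma$ ranges over the maps from vertices to row indices and $uv$ ranges over the edges.
\end{thm}

\begin{thm}[Kempf and Ness~\cite{KN}]\label{thm:KN}
If a tuple of tensors in Hilbert spaces $U_e$ and their duals is balanced, then its orbit under $\prod_e\GL(U_e)$ is closed and its stabiliser is closed under $\dagger$.
\end{thm}

\begin{thm}[First fundamental theorem, see~\cite{GW}]\label{thm:FFT}
Every $\prod_e\GL(U_e)$-equivariant polynomial map from such tuples to a tensor product of spaces $U_e$ and $U_e^*$ is a linear combination of maps that take tensor products of members of the tuple and identity maps, contract factors $U_e$ with factors $U_e^*$, and permute factors.
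\end{thm}

We call $\Phi\colon\End(B)\to\End(B)$ an \emph{averaging map} if it is unital, completely positive, and positive semidefinite as an operator on $\End(B)$. Its eigenvalues lie in $[0,1]$. Its fixed points form a $*$-algebra $\fA$, and $\Phi(aya')=a\Phi(y)a'$ for $a,a'\in\fA$. These are standard consequences of the Schwarz inequality~\cite{Choi}.

We also use textbook facts about linear algebraic groups~\cite{Hum}. In particular, a non-empty closed subsemigroup of $\GL_n(\CC)$ is a group.

\section{Closed holant clones}

\subsection{Clones and their objects}

Fix finitely many Hilbert spaces, called \emph{sorts}. Each has a fixed basis, so that it makes sense to call a tensor algebraic. A \emph{shape} is a tensor product of sorts and their duals. A \emph{holant clone} $\cX$ specifies a subset $\cX(A)$ of each shape $A$. It must contain all scalars and the identity map of each sort. It must also be closed under tensor product, permutation of factors, and contraction of a sort with its dual. Linear maps $A\to B$ are tensors in $B\otimes A^*$, and we write $\cX(A,B)$ for those in $\cX$.

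The clone $\hc S$ generated by a set $S$ consists of the scalar multiples of gadgets over $S$. For a finite set $S$ of algebraic tensors, $\hol(S)$ is the problem of evaluating gadgets over $S$ that have no dangling edges.

A clone is \emph{closed} if each $\cX(A)$ is Zariski closed, and \emph{self-adjoint} if it is closed under $\dagger$. The Zariski closure of a clone is a clone. For the rest of this section, $\cX$ denotes a closed self-adjoint clone.

An \emph{object} is the image of a non-zero orthogonal projection in some $\cX(A,A)$. Tensor products and duals of objects are objects, and we extend the notation $\cX(B)$ and $\cX(B,B')$ to objects by restriction. An \emph{$\cX$-algebra} on an object $B$ is a unital $*$-subalgebra of $\End(B)$ which is itself an object. For an idempotent $P\in\cX(A,A)$, not necessarily orthogonal, let $\Aut(P)$ be the set of those $g=PgP$ in $\cX$ that are invertible on $\im P$. It is a closed submonoid of $\GL(\im P)$, and hence an algebraic group. If $P$ is the orthogonal projection onto $B$, we denote the Lie algebra of this group by $\fg(B)$. It is closed under $\dagger$.

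\begin{lem}\label{lem:basic}
Let $B$ be an object.
\begin{enumerate}[label=(\alph*),noitemsep]
\item If $T\in\cX(B,B)$ is positive semidefinite, then $\cX$ contains $T^s$ for all real $s$, and also the projection onto the top eigenspace of $T$. Non-zero images of maps in $\cX$ and non-zero intersections of objects are objects.
\item If $g_k\in\cX(B,B)$ and $g_k=1+\epsilon_kh+o(\epsilon_k)$, where $0\neq\epsilon_k\to0$, then $h\in\fg(B)$.
\item The commutant and the centre of an $\cX$-algebra are $\cX$-algebras.
\end{enumerate}
\end{lem}
\begin{proof}
(a) A polynomial evaluated at $T^s$ has the form $\sum_jc_j\mu_j^s$ with distinct $\mu_j>0$. If it vanishes at all positive integers $s$, then it vanishes identically. The top projection is a limit of rescaled powers. For images use $(LL^\dagger)^0$, and for intersections use the top eigenspace of $PP'P$.

(b) For large $k$ we have $\log g_k\in\fg(B)$.

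(c) Let $(y_j)$ be an orthonormal basis of the algebra. The map $b\mapsto\sum_jy_jby_j^\dagger$ is the projection onto the algebra with its factors regrouped, so it is in $\cX$. Its image is the commutant. The centre is an intersection.
\end{proof}

\subsection{Classical objects and families}

An object $C$ is \emph{classical} if it has an orthonormal basis $(c_x)_{x\in D}$ such that the copying map $\delta\colon c_x\mapsto c_x\otimes c_x$ is in $\cX$. The elements of $D$ are its \emph{labels}. A \emph{family} in an object $B$ is a list $(\varphi_x)_{x\in D}$ such that $\sum_xc_x\otimes\varphi_x\in\cX(C\otimes B)$ for a classical object $C$. A family of scalars is a \emph{classical function}. The individual members of a family need not lie in $\cX$.

A partial trace of $\delta$ gives $\sum_xc_x$, and hence $\sum_xc_x\otimes c_x\in\cX$. Tensor products of classical objects are classical. It follows that we may apply the clone operations and $\dagger$ to families member by member, identify two indices, and sum over an index. We may also take real powers of a family $(T_x)$ of positive semidefinite operators, by applying Lemma~\ref{lem:basic}(a) to $\sum_x\kb{c_x}\otimes T_x$. A non-zero span of a family is an object. We use these facts without further comment.

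\begin{lem}\label{lem:commutative}
A commutative $\cX$-algebra is a classical object, and its minimal projections $P_x$ form a family.
\end{lem}
\begin{proof}
Let $c_x=P_x/\sqrt{\tr P_x}$ and let $\mu\in\cX$ be the multiplication map. Then $\mu\mu^\dagger c_x=c_x/\tr P_x$. Therefore $\delta=\mu^\dagger(\mu\mu^\dagger)^{-1/2}$ and $P_x=(\mu\mu^\dagger)^{-1/2}c_x$.
\end{proof}

\begin{dfn}
The clone $\cX$ is \emph{noiseless} if, for every object $B$, every averaging map on $\End(B)$ that belongs to $\cX$ is idempotent.
\end{dfn}

\subsection{The clone of a minimal form}

The \emph{clone of a minimal form} $\hat f$ has one sort $V_e$ for each edge, and is the Zariski closure of $\hc{\{\hat f_v\}}$. If $\hat f=0$, then all sorts are zero and we count the clone as noiseless.

\begin{prop}\label{prop:selfadjoint}
The clone of $\hat f$ is self-adjoint, and $\hol(\{\hat f_v\})\le\hol(\cF)$.
\end{prop}
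\begin{proof}
A connected gadget with no dangling edges is either a bare loop, of value $\dim V_e$, or a covering of $\Omega$. The value of a covering is an invariant polynomial in the tuple, so it is the same for $\hat f$ as for $f$. For $f$, the covering is a signature grid over $\cF$. This gives the reduction.

For self-adjointness it suffices to show that each $\hat f_v^\dagger$ is in the clone. Let $A$ be its shape, and fix $m\ge1$. Marginals are multiplicative, so the tuple $\mathbf f=(\hat f_u^{\otimes m})_u$ on the spaces $V_e^{\otimes m}$ is balanced. By Theorem~\ref{thm:KN}, its orbit under $G=\prod_e\GL(V_e^{\otimes m})$ is closed and its stabiliser $H$ is closed under $\dagger$. As $H$ fixes $\hat f_v^{\otimes m}$, it also fixes $w=(\hat f_v^\dagger)^{\otimes m}$.

Thus $g\mathbf f\mapsto gw$ is a regular map on the closed orbit. Extend it to a polynomial map on all tuples, and apply the Reynolds operator. This gives an equivariant polynomial map sending $\mathbf f$ to $w$. A gadget with value $\varphi$ at $\hat f$ has value $\varphi^{\otimes m}$ at $\mathbf f$. By Theorem~\ref{thm:FFT}, therefore, $w$ is a linear combination of tensors $\varphi^{\otimes m}$, where the $\varphi$ are gadgets of shape $A$. So every homogeneous polynomial of degree $m$ that vanishes on these gadgets vanishes at $\hat f_v^\dagger$. This holds for all $m$.
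\end{proof}

\section{Hardness}\label{sec:hard}

Throughout this section, we assume that $\hol(\cF)$ is not \numP-hard. A clone $\cX$ is \emph{admissible} if it is self-adjoint and is the Zariski closure of $\hc S$, for a finite set $S$ of algebraic tensors with $\hol(S)\le\hol(\cF)$. Our aim is to show that admissible clones are noiseless.

\subsection{Simulating elements of the closure}

Fix an admissible clone $\cX$ and such a set $S$. An algebraic tensor $g\in\cX$ is \emph{addable} if $\hol(S\cup\{g\})\le\hol(S)$. Adding it to $S$ does not change $\cX$. For a linear map $z$, let $P(z)$ be the projection onto the sum of the generalised eigenspaces for its non-zero eigenvalues, along the generalised kernel. It lies in the Zariski closure of the powers of $z$.

\begin{lem}\label{lem:group}
If $z\in\hc S(A,A)$ is algebraic, then $P(z)$ is addable. If $P\in\hc S(A,A)$ is idempotent, then every algebraic element of the Zariski closure of $\Aut(P)$ is addable.
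\end{lem}
\begin{proof}
Let $g_1,\ldots,g_r\in\hc S(A,A)$ be algebraic. Suppose that $g$ is algebraic and lies in the closure of the scalar multiples of their products. We first show that $g$ is addable.

Take an instance with $m$ copies of $g$. If we replace every copy by $h$, the value is a linear function of the vector $h^{[m]}$ of degree-$m$ monomials in the entries of $h$. This vector has polynomial length $N$, and $(g_ih)^{[m]}$ is a linear function of $h^{[m]}$. Extending products one letter at a time, and keeping those that enlarge the span, we find in polynomial time products of length at most $N$ whose vectors span those of all products. This span contains $g^{[m]}$, so interpolation gives the required value. In particular, $P(z)$ is addable.

It remains to find finitely many gadgets which, with the scalars, generate a dense subsemigroup of $G=\Aut(P)$. Let $K$ be a number field containing the entries of $S$, and let $\Gamma$ be the set of $K$-rational elements of $G\cap\hc S$. Then $\CC^\times\Gamma$ is dense in $G$, since $G$ is open in $P\cX(A,A)P$. For finite $Y\subseteq\Gamma$, let $G_Y$ be the closed subgroup generated by $Y$ and the scalars. Choose $Y$ to maximise $\dim G_Y$, and let $G_1$ be the identity component of $G_Y$.

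For each $\gamma\in\Gamma$, the group $G_{Y\cup\{\gamma\}}$ also has identity component $G_1$. So $\gamma$ normalises $G_1$ and has finite order modulo $G_1$. Hence $G/G_1$ is a linear algebraic group over $K$ with a dense set of torsion $K$-points. Torsion elements of $\GL_n(K)$ have bounded order. Thus $G/G_1$ has bounded exponent, and so it is finite. Adding finitely many elements of $\Gamma$ to $Y$ therefore gives $G_Y=G$.
\end{proof}

For idempotents in $\cX$, write $P\cong Q$ if $\cX$ contains maps $L=QLP$ and $R=PRQ$ with $RL=P$ and $LR=Q$. This is an equivalence relation. Such maps identify $\Aut(P)$ with $\Aut(Q)$ and preserve spectra. If $Q$ is sufficiently near $P$, then $P\cong Q$: take $L=QP$ and $R=(PQP)^{-1}PQ$, with the inverse taken in $\Aut(P)$.

\begin{lem}\label{lem:object}
Let $P\in\cX(A,A)$ be the projection onto an object. After enlarging $S$ by addable tensors, $\hc S$ contains an idempotent $Q\cong P$.
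\end{lem}
\begin{proof}
Let $Y$ be an irreducible component of $\cX(A,A)$ containing $P$. Let $Y^\circ$ be the open subset of $Y$ on which the rank of $P(z)$ is largest. In the Euclidean topology, $Y^\circ$ is connected and dense in $Y$, and $P(z)$ is continuous on $Y^\circ$. So all these idempotents $P(z)$ are equivalent. By density, $Y^\circ$ contains an algebraic $z_0\in\hc S$. Add $P(z_0)$ to $S$. Let $G=\Aut(P(z_0))$, let $u$ be its number of components, and let $T$ be a maximal torus defined over the algebraic numbers.

Choose $z_k\in Y^\circ$ with $z_k\to P$. The semisimple part of $z_k^uP(z_k)$ lies in the identity component of $\Aut(P(z_k))$. A suitable equivalence $P(z_k)\cong P(z_0)$ therefore carries it to an element $t_k\in T$. The eigenvalues of $t_k$ are the non-zero eigenvalues of $z_k^u$, which approach $0$ and $1$. In a basis that diagonalises $T$, a subsequence of $(t_k)$ converges to a diagonal idempotent $Q$. It is algebraic and lies in the closure of $G$, so it is addable by Lemma~\ref{lem:group}.

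For large $k$ in this subsequence, $Q$ is the spectral projection of $t_k$ for the eigenvalues near $1$. Carrying it back shows that the corresponding spectral projection $Q_k$ of $z_k$ lies in $\cX$, and that $Q_k\cong Q$. Finally, $Q_k\to P$, so $Q_k\cong P$ for large $k$.
\end{proof}

An \emph{Ising gate} is a map $g\in\cX(A\otimes B,A\otimes B)$, for objects $A$ and $B$, such that $g(a_i\otimes b_j)=M_{ij}\,a_i\otimes b_j$ in some bases $(a_i)$ and $(b_j)$, where $M$ has positive entries and rank at least $2$.

\begin{lem}\label{lem:ising}
An admissible clone contains no Ising gate.
\end{lem}
\begin{proof}
Suppose that it does. By Lemma~\ref{lem:object}, we can move the gate into $\Aut(Q_A\otimes Q_B)$, for idempotents $Q_A,Q_B\in\hc S$. The existence of bases of $\im Q_A$ and $\im Q_B$ and of a matrix $M$ giving such a gate is a first-order statement over the reals with algebraic parameters. By the Tarski--Seidenberg theorem, we may take all these data to be algebraic. The gate is then addable by Lemma~\ref{lem:group}.

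Given a graph without isolated vertices, take a closed $A$-wire for each vertex and a closed $B$-wire for each edge. Apply the gate once for each incidence. The resulting value is the partition function in Theorem~\ref{thm:BG} for the matrix $MM^T$. Thus $\hol(\cF)$ is \numP-hard, a contradiction.
\end{proof}

\subsection{Pinning}

\begin{lem}\label{lem:pin}
Let $C$ be a classical object of an admissible clone $\cX$. Then $\cX$ is contained in an admissible clone that contains every basis vector $c_x$ of $C$.
\end{lem}
\begin{proof}
We use induction on $|D|$. The case $|D|=1$ is immediate. Call a partition of $D$ \emph{definable} if the $0$-$1$ matrix $J$ of its equivalence relation is a classical function.

Suppose that some definable partition is neither the partition into singletons nor the partition with one class. Then $\im J$ is classical, with the normalised class sums as its basis and copying map $(J\otimes J)\delta J^{-3/2}$. By induction we can add these class sums. Each class then spans a classical object, and we apply induction to these objects in turn. So we may assume that there is no such partition.

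Let $\Delta=\sum_xc_x^{\otimes3}$. We claim that every $\psi\in\cX(C^{\otimes3})$ sufficiently near $\Delta$ is diagonal. Otherwise, after permuting the arguments, the classical function $N(x,y)=\sum_z|\psi(x,y,z)|^2$ is an invertible non-diagonal matrix with positive diagonal. The support of $M=(NN^T)^{|D|}$ is an equivalence relation. It is definable, by taking the zeroth power of each entry. It is not equality, so it has one class. Then $M$ gives an Ising gate on $C\otimes C$, contrary to Lemma~\ref{lem:ising}. This proves the claim. Consequently, every irreducible component of $\cX(C^{\otimes 3})$ through $\Delta$ consists of diagonal tensors.

Apply Lemma~\ref{lem:object} to $C$, obtaining $Q$, $L$ and $R$. Put $\ell_x=Lc_x$ and $r_x=c_x^\dagger R$. By density, $\hc S$ contains algebraic tensors $\sum_xw_x\ell_x^{\otimes3}$, $\sum_xw'_xr_x^{\otimes3}$, $\sum_xu_x\ell_x$ and $\sum_xu'_xr_x$ in which all coefficients are non-zero. The first of these tensors determines the lines $\CC\ell_x$, so we may rescale the dual bases $(\ell_x)$ and $(r_x)$ to be algebraic. From the four tensors we can build, for any $j$ and $k$, a gadget of size $O(j+k)$ with value $\sum_xw^{jk}_x\ell_x^{\otimes j}\otimes r_x^{\otimes k}$. Its coefficients are non-zero and computable in polynomial time.

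Let $S'=S\cup\{\ell_x,r_x\mid x\in D\}$, and take an instance of $\hol(S')$. For each $x$, replace all occurrences of $\ell_x$ and $r_x$ by one such gadget, with one extra $\ell$-factor left dangling. The result is a gadget $\varphi$ over $S$ of a fixed shape $A$. Its coefficient at $\bigotimes_x\ell_x$ is the required value times a known non-zero number.

We can compute $\varphi$ with an oracle for $\hol(S)$. Indeed, let $U$ be the span of $\cX(A)$. By self-adjointness, the gadgets of shape $A^*$ span $U^\dagger$. So $\varphi\in U$ is determined by its contractions with a fixed finite list of gadgets. Hence $\hol(S')\le\hol(S)$. The closure of $\hc{S'}$ is the least closed clone containing $\cX$ and all $c_x$ and $c_x^\dagger$, so it is self-adjoint.
\end{proof}

\subsection{Infinitesimal interactions}

An \emph{interaction} is an element of $\fg(A\otimes B)$, for objects $A$ and $B$, both of whose partial traces vanish.

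\begin{lem}\label{lem:local}
In an admissible clone, every interaction is zero.
\end{lem}
\begin{proof}
We start with some closure properties, each obtained from Lemma~\ref{lem:basic}(b). Let $h\in\fg(A\otimes B)$. Rewiring $e^{\epsilon h}$ shows that the Lie algebras are closed under tensoring with identities, partial trace and partial transposition. In particular, subtracting the one-factor parts of $h$ leaves an interaction. Rewiring also shows that $\sum_ka_ka'_k\in\fg(A)$ whenever $\sum_ka_k\otimes a'_k\in\fg(A\otimes A)$.

Identify an interaction $h$ on $A\otimes B$ with the map $b\mapsto\tr_B(h(1\otimes b))$ between traceless matrices. The adjoint map is again an interaction, namely $h^\dagger$ with its factors exchanged. If $h'$ is an interaction on $B\otimes B'$, then
\[
\tr_B(e^{\epsilon h}e^{\epsilon h'})=\dim B+\epsilon^2\bigl(\tr_B(hh')+\text{one-factor terms}\bigr)+O(\epsilon^3).
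\]
So the composite map $\tr_B(hh')$ is an interaction.

Fix $A$, and let $\fa\subseteq\End(A)$ be the sum of the images of all interactions between $A$ and other objects. Suppose that $\fa\ne0$. This space is closed under $\dagger$. It is also a Lie algebra, because interactions $\sum_k a_k\otimes b_k$ and $\sum_l a'_l\otimes b'_l$ on $A\otimes B$ and $A\otimes B'$ have commutator $\sum_{k,l}[a_k,a'_l]\otimes b_k\otimes b'_l$. Thus $\fa$ is the orthogonal direct sum of its centre $\mathfrak z$ and simple ideals $\fa_s$. Let $(a_k)$ be an orthonormal basis of Hermitian matrices adapted to this decomposition.

A finite sum of composites of interactions with their adjoints is positive semidefinite with image $\fa$. The orthogonal projection onto $\fa$ is a polynomial in this sum without constant term. Therefore
\[
\textstyle\sum_ka_k\otimes a_k\in\fg(A\otimes A).
\]

Let $U=A\otimes A\otimes A^*\otimes A^*$. Write $a^{(i)}$ for the action of $a\in\fa$ on factor $i$, which is $-a^T$ on a dual factor. The operator $\Gamma=\sum_k(\sum_ia_k^{(i)})^2$ lies in $\fg(U)$. The top eigenspace of $e^{-\Gamma}$ is the space $U_0$ of $\fa$-invariants, so $U_0$ is an object. Let $P$ be its projection, and put
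\[
H=\sum_{i\in\{1,2\}}\sum_ka_k^{(i)}\otimes a_k^{(i)}\in\fg(U\otimes U),\qquad g_\epsilon=(P\otimes P)e^{\epsilon H}(P\otimes P).
\]
Compressing an operator by $P$ has the same effect as first averaging it over the compact group associated with $\fa$ and then compressing. Hence $Pa^{(i)}P=0$ for $a\in\fa_s$.

If $\mathfrak z\ne0$, the first-order term of $g_\epsilon$ is therefore the restriction of $\sum_{i}\sum_{a_k\in\mathfrak z}a_k^{(i)}\otimes a_k^{(i)}$. If $\mathfrak z=0$, the first-order term vanishes. In this case put $\omega_s^{ij}=\sum_{a_k\in\fa_s}a_k^{(i)}a_k^{(j)}$. Schur's lemma gives $Pa_k^{(i)}a_l^{(j)}P=\delta_{kl}\,\omega_s^{ij}P/\dim\fa_s$ for $a_k\in\fa_s$. So the second-order term is the restriction of
\[
\sum_s\sum_{i,j\in\{1,2\}}\frac{\omega_s^{ij}\otimes\omega_s^{ij}}{2\dim\fa_s}.
\]
Each $\omega_s^{ii}$ commutes with the action of $\fa$ on every factor, so all these operators $\omega_s^{ij}$ commute.

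In both cases, $\fg(U_0\otimes U_0)$ contains an element $h=\sum_jK_j\otimes K_j$, where the $K_j$ are commuting Hermitian operators on $U_0$. They come from operators on the first two factors of $U$. These act by left multiplication on $U_0\subseteq\End(A\otimes A)$, which contains the identity. The operators $a_k\otimes1$ and $\omega_s^{12}$ on $A\otimes A$ are traceless and non-zero, so some $K_j$ is not a scalar.

In a joint eigenbasis, $e^h$ is diagonal with entries $M_{xy}=\exp\sum_jK_j(x)K_j(y)$. For some $x$ and $y$,
\[
M_{xx}M_{yy}/M_{xy}^2=\exp\textstyle\sum_j(K_j(x)-K_j(y))^2>1.
\]
Thus $e^h$ is an Ising gate, contrary to Lemma~\ref{lem:ising}.
\end{proof}

\begin{prop}\label{prop:hard}
If $\hol(\cF)$ is not \numP-hard, then every admissible clone is noiseless. In particular, so is the clone of every minimal form.
\end{prop}
\begin{proof}
Let $\Phi\in\cX$ be an averaging map on $\End(B)$. Its fixed points form an $\cX$-algebra $\fA$ by Lemma~\ref{lem:basic}(a). Let $(P_x)_{x\in D}$ be the minimal central projections of $\fA$. By Lemmas~\ref{lem:commutative} and~\ref{lem:pin}, we may enlarge $\cX$ so that it contains every $P_x$. The map $\Phi$ preserves each block $P_x\End(B)P_y$.

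Let $M_k(x,y)$ be the trace of $\Phi^k$ on this block. It is a symmetric non-negative classical function. As $k\to\infty$, it tends to a diagonal matrix with positive diagonal. Suppose that $\Phi$ is non-zero on a block with $x\ne y$. For large $k$, the matrix $M_k$ is then invertible and $M_k(x,y)>0$. The labels connected to $x$ in its support graph form the support of $M_k^{|D|}c_x$, so they span an object. On these labels, $M_k^{|D|}$ is invertible with positive entries, and it gives an Ising gate. Hence $\Phi$ vanishes on all off-diagonal blocks.

Now consider a diagonal block. Write $\im P_x=B_1\otimes B_2$, so that $P_x\fA=\End(B_1)\otimes1$. On this block, $\Phi=\mathrm{id}\otimes\Psi$, where $\Psi$ is an averaging map that fixes only the scalars. Suppose that $\Psi$ is not idempotent. Let $\lambda\in(0,1)$ be its second largest eigenvalue, and let $(b_j)$ be an orthonormal basis of the corresponding eigenspace. The $b_j$ are traceless.

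Regrouping the factors of $\Phi^k$ gives the operator $G_k=\sum_y\Phi^k(y)\otimes y^\dagger\in\cX$ on $\im P_x\otimes\im P_x$, where $y$ ranges over an orthonormal basis of the block. If $\Sigma$ exchanges the two copies of $B_1$, then
\[
G_k=\Sigma\otimes\Bigl(\frac1{\dim B_2}+\lambda^k\sum_jb_j\otimes b_j^\dagger+o(\lambda^k)\Bigr).
\]
The limit $G_\infty\in\cX$ is invertible. Applying Lemma~\ref{lem:basic}(b) to $G_\infty^{-1}G_k$ shows that $\sum_j(1\otimes b_j)\otimes(1\otimes b_j^\dagger)$ is a non-zero interaction. This contradicts Lemma~\ref{lem:local}. So $\Phi$ is idempotent. The last assertion follows from Proposition~\ref{prop:selfadjoint}.
\end{proof}

\section{The structure of noiseless clones}\label{sec:structure}

In this section, $\hat f\neq0$ is a minimal form whose clone $\cX$ is noiseless. No complexity assumption is made.

\subsection{Orthogonality and recovery}

\begin{lem}\label{lem:orth}
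Any two members of a family are proportional or orthogonal. Consequently, every classical function $g(x,y)$ is \emph{rectangular}: any two of its rows have equal or disjoint supports.
\end{lem}
\begin{proof}
The labels of the non-zero members span an object $C$, and we can normalise these members to unit vectors $\varphi_x$. Entrywise multiplication by the Gram matrix $(|\langle\varphi_x,\varphi_y\rangle|^2)$ is an averaging map on $\End(C)$ that lies in $\cX$. It is idempotent, so every entry is $0$ or $1$. For the second statement, apply the first to the rows of $|g|^2$.
\end{proof}

For a non-zero positive semidefinite operator $\rho$ on $A\otimes B$, let $B_0$ be the support of $\rho_B=\tr_A\rho$. Define
\[
\sigma=\rho_B^{-1/2}\rho\,\rho_B^{-1/2},\qquad T(a)=\tr_A((a\otimes1)\sigma),\qquad \cR(\rho)=\im T\subseteq\End(B_0).
\]
Thus $\cR(\rho)$ consists of scalars exactly when $\rho$ is a tensor product. In that case we call $A$ and $B$ \emph{uncorrelated}. Let $T^*$ be the adjoint of $T$, let $s=T^*(1)=\tr_B\sigma$, and define
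\[
\Phi_\rho(b)=T\bigl(s^{-1/2}\,T^*(b)\,s^{-1/2}\bigr).
\]

\begin{lem}\label{lem:petz}
\begin{enumerate}[label=(\alph*),noitemsep]
\item $\Phi_\rho$ is an averaging map on $\End(B_0)$, with image $\cR(\rho)$.
\item Let $\rho$ and $\rho'$ be the marginals on $A\otimes B$ and $A'\otimes B$ of a vector in $A\otimes A'\otimes B$. If $\Phi_\rho$ is idempotent, then $\cR(\rho)$ commutes with $\cR(\rho')$.
\item Let $(\rho_x)$ be a family of positive semidefinite operators on $A\otimes B$. For $\rho_x\ne0$, the map $\Phi_{\rho_x}$ is the orthogonal projection onto the $*$-algebra $\cR(\rho_x)$. These maps, extended by zero, lie in a family. So do the minimal central projections of all the algebras $\cR(\rho_x)$.
\end{enumerate}
\end{lem}
\begin{proof}
(a) Both $T$ and $T^*$ are completely positive maps composed with transposition, so $\Phi_\rho$ is completely positive. It is unital because $T(s^0)=T(1)=1$. The map $a\mapsto s^{-1/2}as^{-1/2}$ is positive definite on the matrices supported on $\im s$, and these include $\im T^*$. So $\Phi_\rho$ is positive semidefinite and has the same image as $T$.

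(b) After we apply $\rho_B^{-1/2}$, the vector is an isometry $J\colon B_0^*\to A\otimes A'$. We have $T(a)^T=J^\dagger aJ$, and similarly for $A'$. The space $\cR(\rho)$ is the fixed algebra of $\Phi_\rho$, so it is spanned by unitaries $u$. The operator $a=s^{-1/2}T^*(u)s^{-1/2}$ satisfies $T(a)=u$. It has norm at most $1$, being the image of $u$ under a positive map that sends $1$ to a projection. As $J^\dagger aJ=u^T$ is unitary, we get $aJ=Ju^T$ and $J^\dagger a=u^TJ^\dagger$. Every $a'\in\End(A')$ commutes with $a$, so $J^\dagger a'J$ commutes with $u^T$.

(c) Let $\rho=\sum_x\kb{c_x}\otimes\kb{c_x}\otimes\rho_x$, regarded as an operator on $(C\otimes A)\otimes(C\otimes B)$. Then $\Phi_\rho\in\cX$, so it is idempotent. It kills the off-diagonal blocks and acts as $\Phi_{\rho_x}$ on block $x$. Thus $\bigoplus_x\cR(\rho_x)$ is an $\cX$-algebra. Apply Lemma~\ref{lem:commutative} to its centre, and trace out $C$.
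\end{proof}

\subsection{Labels and wires}

For each edge $e$, choose a maximal commutative $\cX$-algebra $\cZ_e$ on $V_e$. Denote its minimal projections by $P_\beta$, for $\beta\in D_e$, and their images by $V_\beta$.

Next choose $\cX$-algebras $\fB_{e,1},\fB_{e,2},\ldots$ for as long as possible. Each is to be minimal among the $\cX$-algebras that properly contain $\cZ_e$ and commute with $\cZ_e$ and with all earlier choices. By maximality of $\cZ_e$, each has centre $\cZ_e$, so the process stops. By Lemma~\ref{lem:basic}(c), the joint commutant is then $\cZ_e$. Hence there are decompositions
\[
V_\beta=\bigotimes_iW_{\beta,i}\qquad\text{with}\qquad\fB_{e,i}=\bigoplus_{\beta\in D_e}\End(W_{\beta,i}).
\]
The factors $W_{\beta,i}$ of dimension at least $2$ are called \emph{wires}. We regard $\End(W_{\beta,i})$ as a subalgebra of $\End(V_e)$ supported on $V_\beta$. At the head of $e$ we use the dual spaces.

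Fix a vertex $v$. For an assignment $\alpha$ of labels to its arguments, let $\psi_\alpha$ be the corresponding block of $\hat f_v$. These blocks form a family.

We also need marginals on parts of an argument. Fix a set $I$ of pairs consisting of an argument and an index $i$. Let $\rho^I_\alpha$ be the marginal of $\psi_\alpha$ on the corresponding factors. We give each member of $I$ its own copy of $V_e$, and tensor with the identity on the other factors of $V_\beta$. Up to positive scalars, the operators $\rho^I_\alpha$ then form a family. Indeed, they arise from $\kb{\psi_\alpha}$ by applying the adjoints of the multiplication maps $\bigotimes_i\fB_{e,i}\to\End(V_e)$ and taking partial traces. This padding with identities changes neither the algebras $\cR$ nor whether the maps $\Phi_\rho$ are idempotent.

\begin{lem}\label{lem:allornothing}
Suppose that $\psi_\alpha\ne0$.
\begin{enumerate}[label=(\alph*),noitemsep]
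\item Its marginal on an argument with label $\beta$ is invertible on $V_\beta$.
\item Let $W$ be one of its wires and let $I$ be a set of other wires that is correlated with $W$. Then $\cR(\rho_\alpha^{I,W})=\End(W)$, and $W$ is uncorrelated with the set of all remaining wires.
\end{enumerate}
\end{lem}
\begin{proof}
(a) As $\alpha$ varies, the marginals on the given argument form a family. By Lemma~\ref{lem:orth}, their supports are equal or orthogonal. Each support lies in some $V_\beta$, and together they span $V_e$, by the definition of $V_e$. So the support projections span a commutative $\cX$-algebra containing $\cZ_e$. By maximality, it equals $\cZ_e$.

(b) Keep the indices of $I$ and of $W=W_{\beta,i}$ fixed, and let $\alpha$ vary. By Lemma~\ref{lem:petz}(c), the orthogonal projections onto the algebras $\cR(\rho^{I,W}_\alpha)$ lie in a family. Two of them that have the same label $\beta$ on the argument of $W$ both fix $P_\beta$, by (a). So they are not orthogonal, and by Lemma~\ref{lem:orth} they are equal. Write $\cR_\beta$ for their common image.

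The sum of all these projections is in $\cX$ and has image $\bigoplus_\beta\cR_\beta$. This is an $\cX$-algebra between $\cZ_e$ and $\fB_{e,i}$. It is not $\cZ_e$, so by minimality it is $\fB_{e,i}$. The final claim follows from Lemma~\ref{lem:petz}(b).
\end{proof}

\subsection{Pauli wires}

A set of tensors is \emph{controlled} if a single family contains a non-zero multiple of $\kb\tau$ for each $\tau$ in the set. Controlled sets can be combined by the clone operations and $\dagger$. By Lemma~\ref{lem:orth}, their members are pairwise proportional or orthogonal. A wire $W$ is a \emph{Pauli wire} if $\End(W)$ is spanned by a controlled set that contains its identity. All other wires are \emph{plain}.

\begin{lem}\label{lem:pauli}
For a Pauli wire $W$, the space $\End(W)$ has a controlled orthogonal basis $\cE$ of unitaries which, modulo scalars, is an abelian group.
\end{lem}
\begin{proof}
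Let $\cE$ be a controlled spanning set containing $1$, with zero and proportional elements discarded. It is an orthogonal basis. The set $\{\tau^\dagger\tau'\mid\tau,\tau'\in\cE\}$ is controlled and contains $1$. As $\tr(\tau^\dagger\tau)>0$, each $\tau^\dagger\tau$ is a scalar. So we may take the elements to be unitary.

The set $\{\tau\tau'\}$ is controlled and contains the basis $\cE$. Each product is therefore proportional to a member of $\cE$. Finally, $|\tr(\tau\tau'\tau^\dagger\tau'^\dagger)|^2$ is a restriction of a classical function, up to non-zero factors. It is non-zero when $\tau=1$ or $\tau'=1$, so by rectangularity it is never zero. Thus every commutator is a member of the group that is not orthogonal to $1$, and so it is a scalar.
\end{proof}

Fix such a basis for each Pauli wire. The commutator is a non-degenerate alternating pairing on the group. By the finite Stone--von Neumann theorem, we can therefore identify $W$ unitarily with $\CC^L$, for a finite abelian group $L$, so that $\cE$ consists of the \emph{Weyl operators} up to phases. These are the products of a translation and a multiplication by a character.

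A \emph{stabiliser state} on several Pauli wires is a non-zero vector fixed by a group of multiples of Weyl operators, whose order equals the dimension of the space. Since $|L|\le q$, we can scale such a state so that its non-zero entries are $(2\,q!)$-th roots of unity.

\begin{prop}\label{prop:structure}
Every non-zero block $\psi_\alpha$ is the tensor product of a scalar, a stabiliser state on its Pauli wires, and two-wire tensors that pair up its plain wires.
\end{prop}
\begin{proof}
Let $W$ be a wire of $\psi_\alpha$. By Lemma~\ref{lem:allornothing}(a), it is correlated with the set of all other wires. Let $I$ be an inclusion-minimal set of wires that is correlated with $W$.

\textbf{Case 1}: Suppose that $I=\{W'\}$. Let $R$ be the set of remaining wires. By Lemma~\ref{lem:allornothing}(b), both $W$ and $W'$ are uncorrelated with $R$. Complementary marginals of a vector have equal rank. So the ranks of the marginals satisfy $r_{W'}=r_Wr_R$ and $r_W=r_{W'}r_R$, which gives $r_R=1$. Hence $\psi_\alpha$ has a tensor factor $m$ on $W\otimes W'$, and $m$ is invertible as a matrix.

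The marginal on $W\otimes W'$ gives the map $y\mapsto my^Tm^\dagger$. This map and $(mm^\dagger)^{-1}$ are members of families, up to scalars. If $W'$ is a Pauli wire with basis $\cE$, then $\{m\tau^Tm^{-1}\mid\tau\in\cE\}$ is therefore controlled, and $W$ is a Pauli wire. By symmetry, $W$ and $W'$ are both plain or both Pauli.

\textbf{Case 2}: Suppose that $|I|\ge2$. We show that $W$ is a Pauli wire. Choose $W'\in I$ and put $I'=I\setminus\{W'\}$. Let $\sigma$ be the operator associated with $\rho^{I,W}_\alpha$ before Lemma~\ref{lem:petz}. Regard it as a \emph{vector} in $A\otimes A'\otimes B$, where
\[
A=\End(W'),\qquad A'=\End\bigl(\textstyle\bigotimes I'\bigr),\qquad B=\End(W).
\]
In padded form, a multiple of this vector is a member of a family, so Lemma~\ref{lem:petz}(c) applies to its marginals. Let $\cR$ and $\cR'$ be the subalgebras of $\End(B)$ given by its marginals on $A\otimes B$ and $A'\otimes B$. They commute by Lemma~\ref{lem:petz}(b). Its marginal $\gamma$ on $B$ is invertible by Lemma~\ref{lem:allornothing}(b).

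Taking the inner product of $\sigma$ with $1\in A$ means tracing out $W'$. By minimality of $I$, the result is the tensor product of $1\in B$ with a non-zero element of $A'$. Hence $\gamma^{-1/2}\kb1\gamma^{-1/2}\in\cR$. Tracing out $I'$ instead shows that the same operator lies in $\cR'$. Its support projection $Q_0$ has rank one and is central in $\cR$.

Let $Q_0,Q_1,\ldots$ be the minimal central projections of $\cR$, and write
\[
K_j=\gamma^{1/2}Q_j\gamma^{1/2}=\sum_k\kb{b_{jk}},\qquad b_{jk}\in\End(W).
\]
Up to scalars, the $K_j$ lie in a family. The $b_{jk}$ span $\End(W)$, and $K_0$ is a multiple of $\kb1$. The operators $K_{ij}=\sum_{k,l}\kb{b_{ik}^\dagger b_{jl}}$ arise from $K_i$ and $K_j$ by contraction, so they too lie in a family. Now $K_{00}$ is a multiple of $\kb1$, and $\langle1|K_{jj}|1\rangle>0$. By Lemma~\ref{lem:orth}, each $K_{jj}$ is a multiple of $\kb1$. So every $b_{jk}^\dagger b_{jl}$ is a scalar. For fixed $j$, the $b_{jk}$ are therefore multiples of one unitary $b_j$. The set $\{b_j\}$ is controlled, spans $\End(W)$ and contains a multiple of $1$, as required.

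The two cases show that the plain wires split off in pairs. Let $\chi$ be the remaining factor, normalised to a unit vector in a space of dimension $d$. Up to a scalar, $\kb\chi$ is a marginal of $\psi_\alpha$. So the operators $\tau\kb\chi\tau^\dagger$, where $\tau$ ranges over the $d^2$ Weyl operators, lie in a family up to scalars. By Lemma~\ref{lem:orth}, each $|\langle\chi,\tau\chi\rangle|^2$ is $0$ or $1$. The operators $\tau/\sqrt d$ form an orthonormal basis, so these numbers sum to $d$. Hence exactly $d$ Weyl operators fix $\chi$ up to phase, and $\chi$ is a stabiliser state.
\end{proof}

\section{The dichotomy}

\subsection{Standard networks}

A \emph{standard network} on the graph of $\Omega$ is given by the following data.
\begin{itemize}[noitemsep]
\item For each edge, a partition of $[q]$ into parts called labels. Each part is identified with a product of sets called wires. Each wire is either plain or is identified with an abelian group.
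\item For each vertex, a tensor whose blocks are zero or are given in the product form of Proposition~\ref{prop:structure}.
\end{itemize}
By Section~\ref{sec:structure}, a minimal form with a noiseless clone becomes a standard network after a unitary change of basis on each edge. The orthogonal complement of $V_e$, if non-zero, serves as an extra label on which all blocks vanish. For an assignment $x$ of labels to edges, let $\Lambda(x)$ be the total weight of the colourings with these labels.

\begin{lem}\label{lem:evaluate}
Given $x$ and a standard network with entries in a fixed number field, $\Lambda(x)$ can be computed in polynomial time.
\end{lem}
\begin{proof}
The plain wires form disjoint cycles, each contributing the trace of a product of matrices. The Pauli wires contribute the inner product of two stabiliser states: the product $\chi$ of the states at the vertices, and the product $\theta$ of the states $\sum_a|a\rangle\otimes|a\rangle$ joining the two ends of each wire. We compute this by the usual stabiliser method (see~\cite{BV}), keeping track of the scalar.

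Represent a stabiliser state by generators of its group and one non-zero entry. Any other entry is found by solving linear equations modulo $q!$. Starting from $\chi$, apply in turn the projection onto the fixed space of each generator $\tau$ of the group of $\theta$. The result is zero if a non-trivial phase times a power of $\tau$ lies in the current group. Otherwise it is a stabiliser state, whose group is generated by $\tau$ and the elements of the current group that commute with $\tau$. Linear equations give this group and, from its diagonal elements, a point in the support. The entry at this point is a combination of a bounded number of entries of the previous state. The final vector is $\theta\,\langle\theta,\chi\rangle/\|\theta\|^2$.
\end{proof}

Order the edges $e_1,\ldots,e_m$. Let $\Lambda_t(x_1,\ldots,x_t)$ be the sum of $\Lambda(x)$ over $x_{t+1},\ldots,x_m$.

\begin{lem}\label{lem:marginals}
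Consider the standard network of a minimal form with a noiseless clone. For each $t\geq1$ there are at most $q$ disjoint sets $S_j$, labels $a_j$, and numbers $\gamma_j$ with $|\gamma_j|\le q$, such that
\[
\Lambda_{t-1}(x)=\begin{cases}\gamma_j\,\Lambda_t(x,a_j)&\text{if }x\in S_j,\\0&\text{if $x$ is in none of the sets.}\end{cases}
\]
Membership in each $S_j$ is decided by a circuit of size polynomial in $t$.
\end{lem}
\begin{proof}
We may ignore the extra labels. Inserting the family $(P_\beta)$ on each edge shows that $\Lambda$, and hence $\Lambda_t$, is a classical function. By Lemma~\ref{lem:orth}, the non-zero rows $\varphi_x=\Lambda_t(x,\cdot)$ have at most $q$ directions. Let $S_j$ index the rows with direction $j$. Let $a_j$ be a coordinate of largest modulus in this direction, and let $\gamma_j$ be the sum of the coordinates divided by coordinate $a_j$. This gives the formula.

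Call a relation \emph{definable} if it has the form $\{x\mid g(x,z)\ne0\}$, for a classical function $g$ and a fixed $z$. The relation $S=S_j$ is definable, using $g(x,z)=\langle\varphi_x,\varphi_z\rangle$. Definable relations are closed under conjunction, identification of variables and projection, the last by summing $|g|^2$. By Lemma~\ref{lem:orth}, they are rectangular for every division of their variables into two sets.

Consider the tuples of operations $\mu_i\colon D_{e_i}^3\to D_{e_i}$, for $i<t$, which preserve $S$ when applied coordinatewise. Their tables form a definable relation that contains the three projection operations $\pi_1,\pi_2,\pi_3$. Let $I$ consist of the table positions with arguments $(a,a,c)$, and let $I'$ consist of those with arguments $(a,c,c)$ and $a\ne c$. Now $\pi_1$ agrees with $\pi_2$ on $I$, and $\pi_2$ agrees with $\pi_3$ on $I'$. Rectangularity gives a member $\mu$ that agrees with $\pi_3$ on $I$ and with $\pi_1$ on $I'$. That is, $\mu_i(a,a,c)=c$ and $\mu_i(a,c,c)=a$.

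Store $\mu$ and one element $y\in S$. For each $(i,a,c)$, also store a pair $u,u'\in S$ that agree before position $i$ and have $u_i=a$ and $u'_i=c$, if such a pair exists. To test $x$, go through $i=1,2,\ldots,t-1$. At step $i$, look up the pair for $(i,y_i,x_i)$, reject if there is none, and otherwise replace $y$ by $\mu(y,u,u')$. After this step, $y$ is in $S$ and agrees with $x$ up to position $i$. If $x\in S$, then $y$ and $x$ themselves show that the required pair exists. So the test accepts exactly the members of $S$.
\end{proof}

\subsection{The main theorem}

\begin{thm}\label{thm:main}
Let $q\ge1$, and let $\cF$ be a finite set of algebraic complex-valued functions on the domain $[q]$.
\begin{enumerate}
\item If some connected signature grid over $\cF$ has a minimal form whose clone is not noiseless, then $\hol(\cF)$ is \numP-hard.
\item Otherwise, the language $\{(\Omega,z)\mid Z_\Omega=z\}$ is in $\St$, and $\hol(\cF)\in\FP^{\St}$.
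\end{enumerate}
\end{thm}
\begin{proof}
The first part is Proposition~\ref{prop:hard}. For the second, we may guess and verify the value of each component separately. So let $\Omega$ be connected, with $m\ge1$ edges.

Let $K$ be the number field generated by the values of $\cF$. There are constants $d$ and $c$ such that $d^mZ_\Omega$ has integer coordinates of modulus at most $c^m$ in a fixed integral basis of $K$. We reject $z$ unless it has the same property. Taking the norm to $\QQ$ shows that two distinct numbers with this property differ by at least $2^{-O(m)}$. Choose $\eta=2^{-O(m)}$ so that $(m+2)q^m\eta$ is below this gap.

Let $K'$ be a fixed number field that contains $K$, $i$ and the $(2\,q!)$-th roots of unity, and is closed under complex conjugation. The existential quantifier supplies the following data, of polynomial size:
\begin{itemize}[noitemsep]
\item two tuples $u,w\in\prod_e\GL_q(\QQ(i))$;
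\item a standard network $N$ over $K'$ on the graph of $\Omega$;
\item for each $t$, at most $q$ circuits, with associated labels $a_j$ and numbers $\gamma_j\in\QQ(i)$.
\end{itemize}
Let $G_m$ be the function $\Lambda$ of $N$. Define $G_{t-1}(x)=\gamma_jG_t(x,a_j)$, where $j$ is the first circuit for $t$ that accepts $x$. If none accepts, let $G_{t-1}(x)=0$. By Lemma~\ref{lem:evaluate}, each $G_t(x)$ can be evaluated in polynomial time. The universal quantifier checks the following conditions.
\begin{enumerate}[label=(\roman*),noitemsep]
\item For every colouring $y\colon E\to[q]$, its weights in the transformed networks $uf$ and $wN$ differ by at most $\eta$.
\item For every $t$ and $x$, we have $|G_{t-1}(x)-\sum_aG_t(x,a)|\le\eta$.
\item $|G_0-z|\le\eta$.
\end{enumerate}

Suppose that these conditions hold. Holographic transformations preserve the partition function, so (i) gives $|Z_\Omega-Z_N|\le q^m\eta$. Condition (ii) gives $|Z_N-G_0|\le mq^m\eta$. Together with (iii), this forces $z=Z_\Omega$.

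Conversely, let $z=Z_\Omega$ and let $\hat f$ be a minimal form. Write $\hat f=k''\hat N$, where $k''$ is unitary and $\hat N$ is standard. If $\hat f=0$, take $\hat N=0$. Choose a holographic transformation $g$ with $gf$ arbitrarily close to $\hat f$. On each edge, take a singular value decomposition, so that $g=khk'$ with $k$ and $k'$ unitary and $h$ diagonal. The entries of $h$ may be enormous, but we do not need to write them down. A diagonal transformation preserves the weight of \emph{each} colouring, because its factors at the two ends of an edge cancel. So every colouring has the same weight in $k'f$ as in $hk'f=k^{-1}gf$. The latter network is arbitrarily close to $k^{-1}k''\hat N$.

Thus $u=k'$, $w=k^{-1}k''$ and $N=\hat N$ satisfy (i) with arbitrarily small error. The data from Lemma~\ref{lem:marginals} satisfy (ii) and (iii) with no error.

It remains to round these data. Keep the circuits, the labels and the stabiliser states exactly, and scale the two-wire tensors to norm one. The matrices in $u$ and $w$ are unitary, $|\gamma_j|\le q$, and the scalars in $\hat N$ are at most $\|\hat f\|\le\|f\|=O(\sqrt m)$ in modulus. Each quantity in (i)--(iii) is a polynomial in these data and in the entries of $u^{-1}$ and $w^{-1}$. It has degree $O(m)$ and $2^{O(m)}$ terms, with coefficients of modulus $2^{O(m)}$. Rounding to polynomially many bits therefore preserves the conditions.

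This proves membership in $\St$. A prefix search over $z$ with a $\St$ oracle computes $Z_\Omega$.
\end{proof}

\begin{cor}\label{cor:covers}
Let $\mathcal K$ be a class of signature grids over $\cF$ that is closed under taking connected components and connected finite coverings. Then $\hol(\cF)$ restricted to $\mathcal K$ is either \numP-hard or solvable in $\FP^{\St}$. In particular, this holds for every bipartite holant problem over a finite domain.
\end{cor}
\begin{proof}
The reduction in Proposition~\ref{prop:selfadjoint} queries only connected coverings of $\Omega$. So Section~\ref{sec:hard} applies with the restricted problem in place of $\hol(\cF)$. If that problem is not \numP-hard, then the minimal forms of connected members of $\mathcal K$ have noiseless clones. The second part of Theorem~\ref{thm:main} uses nothing more about an instance.
\end{proof}

\begin{rem}
Unless the polynomial hierarchy collapses, the condition in the first part of Theorem~\ref{thm:main} is necessary as well as sufficient for \numP-hardness. Under the same assumption, the second case coincides with the polynomial-time case for Boolean holant problems~\cite{LMW} and for counting CSPs~\cite{CC}. In general, once the data in the proof are known, $Z_\Omega$ is recovered in polynomial time from the single value $G_0$. A dichotomy between $\FP$ and \numP-hardness would follow from a polynomial-time algorithm for finding these data. We leave this open.
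\end{rem}

\end{document}
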